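\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\fc}{\mathrm{fc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title{Fixed energy universality of Dyson Brownian motion\\ from arbitrary initial data}
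\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Dyson Brownian motion with $N$ particles, any $\beta>0$, and arbitrary deterministic initial data. To each time $t$ and energy $E$ we attach an explicit number $\Lambda$, computed from the free convolution and comparable to $Nt$ in the regular bulk. We prove that the local statistics at the fixed energy $E$ converge to $\Sine$ if and only if $\Lambda\to\infty$. The correlation functions converge at the rate $\Lambda^{-\min(1,2/\beta)}$, uniformly in the initial data. For the deformed GOE this gives the optimal error $O(1/(Nt))$ in the regular bulk. Along the way we prove a local law with no hypotheses and no logarithmic corrections.
\end{abstract}

\tableofcontents

\section{Introduction}

The Wigner--Dyson--Mehta conjecture predicts that the local eigenvalue statistics of a large random matrix depend only on its symmetry class. One may ask for this after averaging over an energy window, for gaps with fixed labels, or at a fixed energy. We are concerned with the last formulation. The standard proof has three steps: a local law, universality for matrices with a small Gaussian component, and a comparison which removes that component. The second step is a statement about Dyson Brownian motion (DBM), and it raises three questions. From which initial data does DBM reach local equilibrium at a given energy, after what time, and how fast?

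For $\beta=2$ there is a contour integral formula for the correlation functions, which was analyzed in \cite{J,EPRSY,Sh,CNV}. For $\beta=1$, fixed energy universality was first proved by Bourgade, Erd\H{o}s, Yau and Yin \cite{BEYY} for Wigner initial data. Averaged energy and gap universality for more general initial data were obtained in \cite{LY,ES}.

The closest earlier result is that of Landon, Sosoe and Yau \cite[Theorem 2.2]{LSY}. They take classical $\beta$ and assume that the density of the initial data $V$ is bounded above and below, down to a scale $g\ge N^{-1+\delta}$, in a window of size $G$. For $gN^\sigma\le t\le N^{-\sigma}G^2$ they prove fixed energy universality with an error $N^{-c}$, for some small $c>0$. Later, Bourgade \cite{B} obtained essentially optimal relaxation estimates for gaps, with Wigner initial data. Very recently Bourgade and Huang \cite{BH}, for rational $\beta$, and Riabov \cite{Ri}, for all $\beta$, showed that the loop equations characterize $\Sine$. This gives a general criterion for convergence, without a rate. At a regular edge, universality of DBM is known for all $\beta>0$ \cite{HXX}.

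In this paper we make no assumption on the initial data, and we allow every $\beta>0$. We show that a single number $\Lambda$, defined in \eqref{Lambda}, governs local equilibrium. Convergence to $\Sine$ holds exactly when $\Lambda\to\infty$, however slowly, and the error in the correlation functions is $O(\Lambda^{-\min(1,2/\beta)})$. We prove that the exponent is optimal for $\beta\le2$. For even $\beta$ it matches the known expansion of the Gaussian density \cite{DF}. We do not prove a matching lower bound for the other values $\beta>2$.

Several ideas come from earlier work. The local law uses characteristics, as in \cite{HL}. For $\beta$-ensembles, a local law without logarithms is due to \cite{BMP}. Homogenization, and the use of mesoscopic fluctuations to remove the energy average, originate in \cite{BEYY,LSY}. The observable that we homogenize is a conditional expectation of the one introduced in \cite{B}. Our monotonicity lemma is an infinitesimal version of the gap comparison for DBM, see \cite{MV}. The idea of identifying the limit by integration by parts is that of \cite{BH}. We implement it with the spectral weights of \cite{DE} and the phase diffusion of \cite{KS,VV}, and this makes it quantitative.

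\subsection{Applications}

For $\beta=1,2,4$ the results apply to $V+\sqrt t\,W$, where $W$ is a Gaussian matrix. Under the hypotheses of \cite{LSY} one has $\Lambda\asymp Nt$, by the estimates on the free convolution in \cite[Section 7]{LY}. Their theorem therefore holds with error $C/(Nt)$. Since our constants do not depend on $V$, the results can also be applied conditionally on random initial data.

The energy may approach an edge or a cusp. For example, if $V=0$ and $t=1$ then $\Lambda=2\pi^3N\rho_{\mathrm{sc}}(E)^3$. The condition $\Lambda\to\infty$ then reads $N^{2/3}(2-|E|)\to\infty$, as in \cite{VV}.

\subsection{Overview}

Section \ref{s:model} states the results. Section \ref{s:local} proves the local law and reduces the problem to regular data. Section \ref{s:homog} contains the homogenization estimate. Section \ref{s:stein} proves universality averaged over one mean spacing. The main results are proved in Section \ref{s:main}.

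\section{Model}\label{s:model}

Fix $\beta>0$ and real numbers $V_1\le\dots\le V_N$. We consider the ordered solution of
\begin{equation}
\dd\lambda_i=\sqrt{\frac{2}{\beta N}}\,\dd B_i+\frac1N\sum_{j\ne i}\frac{\dd t}{\lambda_i-\lambda_j},\qquad \lambda_i(0)=V_i .
\end{equation}
It exists and is unique for every $\beta>0$, and its drift is locally integrable in time \cite{CL}.

\subsection{Free convolution}

Let $m_V(z)=N^{-1}\sum_i(V_i-z)^{-1}$. For $z\in\cc_+$ the equation $\omega=z+tm_V(\omega)$ has a unique solution $\omega\in\cc_+$, and $m_{\fc,t}(z)=m_V(\omega)$ is the Stieltjes transform of a probability density $\rho_{\fc,t}$. Both $\omega$ and $m_{\fc,t}$ extend continuously to $\rr$ \cite{Bi}. For $t>0$ and $\rho_{\fc,t}(E)>0$ we define
\begin{equation}\label{Lambda}
\Lambda=Nt\,\bigl(\pi\rho_{\fc,t}(E)\bigr)^2\,\bigl|1-tm_V'(\omega)\bigr|,\qquad \omega=E+tm_{\fc,t}(E).
\end{equation}
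It follows from \eqref{Red} below that $\Lambda$ is at least half the number of $V_i$ within distance $\Im\omega$ of $\Re\omega$.

\subsection{Fixed energy universality}

Put $\xi_i=\pi N\rho_{\fc,t}(E)(\lambda_i(t)-E)$. We normalize $\Sine$ to have intensity $1/\pi$. It is the limit in law of $\sum_i\delta_{\xi_i}$ for $V=0$, $t=1$, $E=0$ \cite{VV}. Below, $\sum^{\ne}$ denotes a sum over $k$-tuples of distinct indices.

\begin{thm}\label{t:main}
Let $\beta>0$, $k\ge1$ and $O\in C_c^\infty(\rr^k)$. There is a constant $C=C(\beta,k,O)$ such that, for all $N,V,t,E$ with $\Lambda\ge1$,
\[
\Bigl|\ee\sum\nolimits^{\ne}O(\xi_{i_1},\dots,\xi_{i_k})-\ee_{\Sine}\sum\nolimits^{\ne}O(\xi_{i_1},\dots,\xi_{i_k})\Bigr|\le C\Lambda^{-\min(1,2/\beta)} .
\]
\end{thm}

\begin{thm}\label{t:iff}
Let $\beta>0$. Along any sequence $(N,V,t,E)$ with $\rho_{\fc,t}(E)>0$, the point process $\sum_i\delta_{\xi_i}$ converges in law to $\Sine$ if and only if $\Lambda\to\infty$.
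\end{thm}

\begin{prop}\label{p:lower}
Let $\beta>0$, $V=0$, $t=1$ and $k=1$. Suppose that $\int O=0$ and $\int yO(y)\dd y\ne0$. For large $N$, the supremum over $|E|\le1$ of the error in Theorem \ref{t:main} is at least $c/N$.
\end{prop}

\noindent\textbf{Remark.} For even $\beta$, the density of the Gaussian ensemble has an oscillating correction of exact order $N^{-2/\beta}$ \cite[(21)]{DF}. This is the source of the second exponent in Theorem \ref{t:main}.

\subsection{Local law}

\begin{thm}\label{t:local}
There is $L_0=L_0(\beta)$ such that, for all $N,V,t$, all $z=E+\ii\eta\in\cc_+$ and all $L\ge L_0$,
\[
\pp\Bigl[\Bigl|\frac1N\sum_i\frac1{\lambda_i(t)-z}-m_{\fc,t}(z)\Bigr|>\frac{L}{N\eta}\Bigr]\le e^{-L}.
\]
\end{thm}

\subsection{Proof strategy}

\begin{enumerate}
\item \textbf{Regularization.} By the local law, we may restart the process at a time from which the initial Stieltjes transform is almost constant.
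\item \textbf{Homogenization.} At a fixed time the particles form a log-gas with a many-body force. Using convexity and monotonicity properties of the Dunkl heat kernel, we show that near $E$ this force is constant up to $O(1/\Lambda)$.
\item \textbf{Averaged energy.} An integration by parts compares the log-gas with the Brownian carousel. The local statistics turn out to be periodic in the energy, with universal mean, up to $O(1/\Lambda)$.
\item \textbf{Removal of the average.} The periodic part of a conditional expectation is a martingale. Wirtinger's inequality bounds its quadratic variation from below, which forces decay with the exponent $2/\beta$.
\end{enumerate}

\subsection{Notation}

We write $\theta=\beta/2$, $\kappa=2/\beta-1$, $\eta=\Im z$, and $\|\cdot\|_p$ for the norm in $L^p(\pp)$. Constants may depend on $\beta$, $k$ and $O$. They depend on $p$ only where this is indicated.

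Except in Section \ref{s:lower} we work with $x(s)=\lambda(Ns)$ and $v=V$, and $t$ denotes the final time in these units. Set
\begin{equation}\label{defS}
S_s(z)=\sum_i\frac1{x_i(s)-z},\qquad m_s(z)=S_0(\omega_s(z)),\qquad \omega_s(z)=z+sm_s(z),\qquad D_s=S_s-m_s .
\end{equation}
Thus $m_s=Nm_{\fc,Ns}$ and $\partial_sm=mm'$. With $d(z)=1-tS_0'(\omega_t(z))$ and $\Lambda(z)=|d(z)|\Im\omega_t(z)$, we have $\Lambda=\Lambda(E)\Im m_t(E)$. The problem is invariant under translations and under the scaling $(x,s)\mapsto(\alpha x,\alpha^2s)$. We always use this to make $\Im m_t(E)=1$.

Let $G$ be the Stieltjes transform of a finite positive measure $\nu$, plus a real constant. Then $|G^{(j)}|\le j!\,\eta^{-j}\Im G$. As functions of $\eta$, the quantity $\eta\Im G$ increases and $\eta^{-1}\Im G$ decreases. With $J_G=\eta^2\int|x-z|^{-4}\dd\nu(x)$, a direct calculation gives
\begin{equation}\label{J}
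J_G\le\frac{\Im G}\eta,\qquad \Re G'=\frac{\Im G}{\eta}-2J_G,\qquad |\eta G''-\Im G'|\le10J_G .
\end{equation}

\section{Local law and regularization}\label{s:local}

\subsection{Proof of Theorem \ref{t:local}}

Fix $t$ and $z$, and put $\mu=m_t(z)$. The \emph{characteristic} through $(t,z)$ is $z_s=z+(t-s)\mu$, and $m_s(z_s)=\mu$. Let $\eta_s=\Im z_s$ and $n_s=\eta_s\Im\mu$, so that $\int_0^s\eta_r^{-2}\dd r\le1/n_s$. Evaluate all functions at $(s,z_s)$. By It\^o's formula,
\begin{equation}\label{dD}
\dd D=\Bigl(DS'+\frac\kappa2S''\Bigr)\dd s+\dd\mathcal M,\qquad \dd\langle\mathcal M,\bar{\mathcal M}\rangle=\frac2\beta\,\eta^{-2}J_S\,\dd s,\qquad D_0=0 .
\end{equation}
Put $Y=\eta D-\ii\kappa/2$. The shift absorbs the leading part of $\eta S''$, and \eqref{J} gives
\begin{equation}\label{dY}
\dd Y=\Bigl[(\ii\Im S'-2J_S)Y+O(J_S)+O\bigl((1+|Y|)^2\eta^{-2}\bigr)\Bigr]\dd s+\eta\,\dd\mathcal M .
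\end{equation}
Let $\Xi_s(z)=1+\eta\sup_{|w-z|\le\eta/2}|D_s(w)|$. By \eqref{J} and Cauchy's formula, $|J_S-J_m|\le C\Xi\eta^{-2}$.

We must show that $\pp[\eta|D|>L]\le e^{-L}$ for all $t$ and $z$. This is trivial for $L\ge2N$. By downward induction we may assume that $L<2N$ and that the bound is known for all $L'\ge2L$. Cauchy's formula then gives $\|\Xi\|_{2L}\le CL$ everywhere.

Suppose first that $n_t\ge L/10$. Replace $J_S$ by the deterministic quantity $J_m\ge0$ in the drift of \eqref{dY}, at the cost of $O(\Xi^2\eta^{-2})$. Solve the resulting linear equation. The factor $\exp(\ii\int\Im S')$ has modulus one, and $\int_0^s\exp(-2\int_r^sJ_m)J_m\,\dd r\le1/2$. The Burkholder--Davis--Gundy inequality therefore gives
\[
\|Y_s\|_L\le C\sqrt L\,(1+L^2/n_s).
\]
Let $s_1$ be the last time in $[0,t]$ with $n_s\ge L^2$, or $s_1=0$ if there is none. Then $|Y_{s_1}|\le C\sqrt L$ outside an event of probability $e^{-2L}$.

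After $s_1$, stop the process when $|Y|$ reaches $L^{3/4}$. Before stopping we have $J_S\le2\Im\mu/\eta$, so that $\int_{s_1}J_S\,\dd s\le C\log L$. By \eqref{dY}, the drift of $(1+|Y|^2)^{1/2}$ contributes at most $C\log L+CL^{3/2}/n_t\le C\sqrt L$. Its martingale part has quadratic variation at most $C\log L$. So the process is stopped with probability at most $e^{-2L}+\exp(-cL^{3/2}/\log L)$. For large $L$ we obtain $\pp[\eta|D_t(z)|>L/4]\le e^{-L}$.

If $n_t<L/10$, choose $z'=E+\ii\eta'$ above $z$ with $\eta'\Im m_t(z')=L/10$. This is possible because $\eta'\Im m_t(z')$ increases to $N$. For $G=S_t$ and $G=m_t$, monotonicity gives $\eta|G(z)-G(z')|\le\eta'\Im G(z')$. Hence $\eta|D_t(z)|\le2\eta'|D_t(z')|+L/5$, and the first case completes the induction. \qed

\medskip
We record two consequences. First, $\|\Xi\|_p\le Cp$. Second, for $\varphi\in C_c^\infty(\rr)$ and $L>0$, the Helffer--Sj\"ostrand formula gives
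\begin{equation}\label{HS}
\sum_i\varphi(x_i(t)/L)-\frac1\pi\int\varphi(x/L)\Im m_t(x)\,\dd x=\Re\int_{\cc_+}k_\varphi(z)\,L\eta\,D_t(Lz)\,\dd^2z ,
\end{equation}
where $k_\varphi$ is bounded, has bounded support, and depends only on $\varphi$. So the left side has $L^p$ norm at most $C_\varphi p$.

\subsection{Reduction to regular data}

Let $z_0\in\cc_+\cup\rr$ be such that $\omega_0=\omega_t(z_0)$ has imaginary part $y>0$, and write $d=d(z_0)$. Since $t\Im S_0(\omega_0)\le y$, \eqref{J} gives
\begin{equation}\label{Red}
\Re d\ge2tJ_{S_0}(\omega_0)>0,\qquad ty|S_0''(\omega_0)|\le6|d| .
\end{equation}
Also $t|S_0'''|\le CtJ_{S_0}(\omega_0)y^{-2}\le C|d|y^{-2}$ within distance $y/2$ of $\omega_0$. Hence, for a small universal $\epsilon>0$,
\begin{equation}\label{univ}
|1-tS_0'(\zeta)-d|\le|d|/4\qquad\text{for }|\zeta-\omega_0|\le\epsilon y .
\end{equation}
So $\zeta\mapsto\zeta-tS_0(\zeta)$ is univalent on this disc, and its image contains the disc of radius $\epsilon\Lambda(z_0)/2$ about $z_0$. On $\cc_+$ its inverse is $\omega_t$. If $E$ lies in the latter disc then $\Lambda(E)\ge\Lambda(z_0)/4$. In all cases,
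\begin{equation}\label{Lcomp}
\Lambda(z_0)\le C(|z_0-E|+\Lambda).
\end{equation}

Now translate $v$ so that $\omega_t(E)=\ii t$. Then $S_0(\ii t)=\gamma+\ii$ for some real $\gamma$, and $E=-\gamma t$. We pass to a moving frame. That is, we replace $x_i(s)$ by $x_i(s)+\gamma s$, $S_s(z)$ by $S_s(z-\gamma s)-\gamma$, and $m_s$ likewise. Each particle acquires the drift $\gamma$, and
\[
S_s(z)=\sum_i\frac1{x_i(s)-z}-\gamma .
\]
The other relations in \eqref{defS} and the local law are unchanged. In this frame $E=0$, $m_t(0)=\ii$ and $\xi_i=x_i(t)$. We use it until the end of Section \ref{s:two}.

\begin{defn}
Fix a small $\epsilon_0>0$ and a large $t_0$. Data $(v,\gamma)$ are \emph{$t$-regular} if $t\ge t_0$ and $|S_0(\omega)-\ii|\le\epsilon_0$ for $|\omega-\ii t|\le t/2$. We then put $\fe=t^{-1}+|S_0(\ii t)-\ii|$.
\end{defn}

\begin{lem}\label{l:reg}
If $\Lambda\ge1$, the number of $x_i(t)$ in a fixed bounded interval has uniformly exponential tails. There is $c_1>0$ such that, for $t_0\le\tau\le c_1\Lambda$, the data $(x(t-\tau),\gamma)$ are $\tau$-regular with probability at least $1-Ce^{-c\tau}$. With $\Xi=\Xi_{t-\tau}(\ii\tau)$, they satisfy
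\[
\fe\le\Xi/\tau,\qquad \tau|S'_{t-\tau}(\ii\tau)|\le C\tau/\Lambda+C\Xi/\tau .
\]
\end{lem}

\begin{proof}
We have $\Lambda=t|d|$, and $|S_0'|\le C/t$ on the disc $|\zeta-\ii t|\le\epsilon t$. For $0\le\tau\le c\Lambda$, \eqref{univ} shows that the derivative of $\zeta-(t-\tau)S_0(\zeta)$ is within $|d|/2$ of $d$ on this disc. This map sends $\ii t$ to $\ii\tau$. Hence $m_{t-\tau}(\ii\tau)=\ii$, and $|m_{t-\tau}'|\le C/\Lambda$ on $\{z\in\cc_+:|z-\ii\tau|\le\epsilon\Lambda/2\}$. Taking $\tau=0$ gives $\Im m_t(\ii)\le C$ when $\Lambda\ge1$. All the claims now follow from the local law.
\end{proof}

\section{Homogenization}\label{s:homog}

Throughout this section the data are $t$-regular. Let $0.9t\le s\le t$ and $|z|\le t/5$. The map $\omega\mapsto z+sS_0(\omega)$ is a contraction of the disc $|\omega-\ii t|\le2t/5$. So $\omega_s$ and $m_s$ extend analytically to $|z|\le t/5$, with $|m_s-\ii|\le\epsilon_0$. Moreover
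\begin{equation}\label{mflat}
|m_t(z)-\ii|\le C(\fe+|z|/t).
\end{equation}

\subsection{The heat kernel}

Let $\cL$ be the generator of $x(s)$, and let $\Delta(x)=\prod_{i<j}(x_j-x_i)$. We use the following facts \cite{R1,R2,De}. Let $s_{ij}$ exchange the $i$th and $j$th coordinates, and let $T_i=\partial_i+\theta\sum_{j\ne i}(x_i-x_j)^{-1}(1-s_{ij})$ be the Dunkl operators. For $\gamma=0$,
\begin{equation}\label{dunkl}
\frac1\beta\sum_iT_i^2=\cL+\sum_{i<j}\frac{s_{ij}-1}{(x_i-x_j)^2}.
\end{equation}
This operator generates a Markov process $X$ on $\rr^N$, whose semigroup commutes with each $T_i$. The ordered coordinates of $X$ form a DBM. The transition density of $X$ with respect to $|\Delta(x)|^\beta\dd x$ is
\[
\Gamma_s(v,x)=c_s\,e^{-\beta(|x|^2+|v|^2)/4s}\,\mathsf E(x,\beta v/2s).
\]
The Dunkl kernel $\mathsf E$ is symmetric, is invariant under simultaneous permutations of its arguments, and satisfies $T_i^x\mathsf E(x,y)=y_i\mathsf E(x,y)$. Finally, $\mathsf E(\cdot,y)$ is the Laplace transform of a compactly supported probability measure.

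Thus $x(s)$ has density $f_s|\Delta|^\beta$ on the chamber $x_1<\dots<x_N$, where $f_s(x)=\sum_{\varpi}\Gamma_s(\varpi v,x-\gamma s)$ and $\varpi$ runs over permutations. For a function $h$ put
\[
u_i^h(s,x)=\frac1{f_s(x)}\sum_\varpi h\bigl((\varpi v)_i\bigr)\,\Gamma_s(\varpi v,x-\gamma s).
\]
This is the conditional mean of $h(v_l)$ given $x(s)=x$, where $X_l(s)$ is the $i$th smallest coordinate of $X(s)$. For $s>0$ it is smooth, with bounded $x$-derivatives. Since $T_l=\partial_l$ on symmetric functions, the commutation property gives
\begin{equation}\label{grad}
\sum_lh(v_l)\,\partial_{v_l}\ee\,G(x(t))=\ee\sum_iu_i^h\,\partial_iG(x(t))
\end{equation}
for smooth symmetric $G$ with bounded derivatives. Define
\[
F_i=\beta^{-1}\partial_i\log f_s-\gamma,\qquad U_i=x_i+2sF_i,\qquad K_s(z)=\gamma^2+2\sum_i\frac{F_i}{x_i-z}.
\]
The eigenvalue equation for $\mathsf E$ gives $U_i=u_i^{\mathrm{id}}-\gamma s$. Laplace transforms are log-convex, so
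\begin{equation}\label{convex}
\operatorname{Hess}\log f_s\ge-\beta/(2s),\qquad \partial_iU_i\ge0 .
\end{equation}
For a vector field $\sigma$, let $\dv\sigma$ be its divergence with respect to the density $f_s|\Delta|^\beta$. This density vanishes on the walls of the chamber, so $\ee[G\dv\sigma+\sigma\cdot\nabla G]=0$. The usual loop equation calculation reads
\begin{equation}\label{loop}
\dv\Bigl(\frac1{x_i-z}\Bigr)_i=-\theta\,(S^2+\kappa S'-K).
\end{equation}

The following is the main result of this section.

\begin{thm}\label{t:homog}
Let the data be $t$-regular. Put $\psi(x)=t^2/(x^2+t^2)$ and $\alpha=\sum_l\psi(v_l)^2/\sum_l\psi(v_l)$. At time $t$, for all $p\ge2$ and $A>0$,
\begin{gather}
\|K(2\ii)+1\|_p+\|K'(2\ii)\|_p+\Bigl\|\sum_i\frac{|F_i|}{|x_i-2\ii|^3}\Bigr\|_p\le C_p\,\fe,\label{force}\\
\Bigl\|\max_{|x_i|\le A}|u_i^\psi-\alpha|\Bigr\|_p\le C_{p,A}\,\fe .\label{hom}
\end{gather}
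\end{thm}

\subsection{A priori estimates}

\begin{lem}\label{l:mono}
If $h$ is continuous and nondecreasing, then $u_1^h\le\dots\le u_N^h$ on the chamber. In particular $U_1\le\dots\le U_N$.
\end{lem}

\begin{proof}
We may take $\gamma=0$. Let $(\mathcal Bu)_i=\sum_{j\ne i}(u_j-u_i)/(x_i-x_j)^2$. By \eqref{dunkl}, $\partial_s(fu)=(\cL+\mathcal B)(fu)$. The differences $g_i=f(u_{i+1}-u_i)$ therefore solve $\partial_sg=(\cL+\mathcal A)g$, where the $l$th column of $\mathcal A$ lists the increments of the vector $\mathcal B1_{\{\cdot>l\}}$. This vector is nonnegative and increasing on $\{1,\dots,l\}$, and nonpositive and increasing on $\{l+1,\dots,N\}$. So $\mathcal A$ has nonnegative off-diagonal entries and nonpositive column sums. Hence $\sum_{i:g_i<0}(\mathcal Ag)_i\ge0$.

For smooth convex Lipschitz $\Phi$, integration by parts gives $\int\Phi'(g_i)\cL g_i\,|\Delta|^\beta\dd x\le0$. The function $|\Delta|^\beta\mathcal Ag$ is integrable, because $u_i=u_j$ when $x_i=x_j$. Letting $\Phi$ tend to the negative part, we see that $\ee\sum_i(u_{i+1}-u_i)_-$ is nonincreasing in $s$. It tends to zero as $s\to0$, since $X(s)\to v$.
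\end{proof}

\begin{lem}\label{l:apriori}
Write $\langle x\rangle=|x-\ii t|$. For $0.9t\le s\le t$, $p\ge2$, and $z\in\cc_+$ with $|z|\le t/6$,
\begin{equation}\label{apriori}
\Bigl\|t\sum_i\frac{U_i^2}{\langle x_i\rangle^4}\Bigr\|_p\le(Cp)^C,\qquad \|K_s(z)-m_s(z)^2\|_p\le(Cp)^C(\eta^{-1}+\eta^{-2}).
\end{equation}
\end{lem}

\begin{proof}
Let $n\ge1$ be an integer and $\varphi_i=\langle x_i\rangle^{-2n-2}$. We use $\ee\dv(\varphi_iU_i^{2n-1})_i=0$. We have $\partial_iU_i\ge0$, and Lemma \ref{l:mono} gives $\sum_{i\ne j}\min(\varphi_i,\varphi_j)U_i^{2n-1}/(x_i-x_j)\ge0$. Therefore
\[
0\ge\ee\sum_i\varphi_iU_i^{2n-1}\Bigl[\frac{U_i-x_i}{2s}+\frac{\partial_i\varphi_i}{\beta\varphi_i}+\gamma+\sum_{j\ne i}\frac{(1-\varphi_j/\varphi_i)_+}{x_i-x_j}\Bigr].
\]
Put $r=\langle x_i\rangle$. Treating $|x_j|\le2r$ and $|x_j|>2r$ separately, we find that the $j$th summand equals $(-x_j+O(nr))/(x_j^2+r^2)$. So the last two terms in the bracket are $O(n|S(\ii r)|)=O(nr|S(\ii t)|/t)$. The bracket is thus $(2s)^{-1}[U_i+O(n\langle x_i\rangle(1+|S(\ii t)|))]$. Now $\sum_i\langle x_i\rangle^{-2}=\Im S(\ii t)/t$, and $\|S(\ii t)\|_p\le Cp$ by the local law. H\"older's inequality gives
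\[
\ee\,t\sum_i\langle x_i\rangle^{-2}\bigl(U_i/\langle x_i\rangle\bigr)^{2n}\le(Cn)^{2n}\,\ee(1+|S(\ii t)|)^{2n+1}\le(Cn)^{Cn}.
\]
Another application of H\"older's inequality proves the first bound.

For the second, let $\varphi$ be the real or imaginary part of $\pm\frac12\eta(\eta\wedge1)/(x-z)$. Then $|\varphi'|\le1/2$, so $x_i\mapsto x_i+\varphi(x_i)$ is a diffeomorphism of the chamber. Make this change of variables in $\int f_s|\Delta|^\beta=1$. Using \eqref{convex} and $\log(1+u)\ge u-u^2$ for $|u|\le1/2$, we get
\[
\ee\exp\bigl(\dv(\varphi(x_i))_i-CZ\bigr)\le1,\qquad Z=1+\bigl((\eta\wedge1)\Im S(z)\bigr)^2 .
\]
Since $\|Z\|_p\le Cp^2$, the divergence has $L^p$ norm at most $Cp^2$. The claim follows from \eqref{loop} and the local law.
\end{proof}

The functions $u^h_i$ are conditional expectations, so we use It\^o's formula in weak form. We say that a smooth symmetric function $Q_s(x)$ has \emph{drift} $\mathfrak b$ and \emph{noise} $\sigma=(\sigma_i)$ if
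\[
\frac{\dd}{\dd s}\ee[Q_sG]=\ee\Bigl[\mathfrak bG+Q_s\cL G+\frac2\beta\,\sigma\cdot\nabla G\Bigr]
\]
for all smooth symmetric $G(x)$ with polynomially bounded derivatives. For real $Q$ and convex $\Phi$, take $G=\Phi'(Q_s)$ with $s$ frozen. This gives
\[
\frac{\dd}{\dd s}\ee\,\Phi(Q)=\ee\Bigl[\Phi'(Q)\mathfrak b+\frac{\Phi''(Q)}\beta\bigl(2\sigma\cdot\nabla Q-|\nabla Q|^2\bigr)\Bigr]\le\ee\Bigl[\Phi'(Q)\mathfrak b+\frac{\Phi''(Q)}{\beta}|\sigma|^2\Bigr].
\]
Apply this to real and imaginary parts. For even integers $p$ we obtain
\begin{equation}\label{energy}
\|Q_{s_2}\|_p\le C\|Q_{s_1}\|_p+C\int_{s_1}^{s_2}\|\mathfrak b\|_p\,\dd s+C\Bigl(p\int_{s_1}^{s_2}\bigl\||\sigma|\bigr\|_p^2\,\dd s\Bigr)^{1/2}.
\end{equation}
By \eqref{loop},
\begin{equation}\label{zero}
\text{the zero function has drift }-(S^2+\kappa S'-K)\text{ and noise }\bigl((x_i-z)^{-1}\bigr)_i .
\end{equation}

Let $R^h(z)=\sum_iu_i^h/(x_i-z)$. Then $\ee[R^hG]=\sum_lh(v_l)\,\ee[G/(X_l(s)+\gamma s-z)]$. The operator \eqref{dunkl}, with the drift $\gamma$ added, maps $(x_l-z)^{-1}$ to $S(z)(x_l-z)^{-2}+\kappa(x_l-z)^{-3}$. So with $R=R^h$ and $u=u^h$,
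\begin{equation}\label{adv}
R\text{ has drift }SR'+\frac\kappa2R''\text{ and noise }-\frac{u_i}{(x_i-z)^2}.
\end{equation}
The same holds, with $u=U$, for
\[
R^\circ:=zS+sK=R^{\mathrm{id}}-N-\gamma(z+sS),\qquad R^\circ_0=zS_0 .
\]

\subsection{Proof of Theorem \ref{t:homog}}

Fix a continuous nondecreasing $h$ with $|h|\le t$. Subtract a real constant from $R^h$ so that $\Re R^h_0(\ii t)=0$. We treat the two pairs $(u,R)=(u^h,R^h)$ and $(U,R^\circ)$ together. In both cases $u_i$ is nondecreasing in $i$, and $R$ differs from $\sum_iu_i/(x_i-z)$ by a real affine function of $z$. Also $|R_0|\le Ct$ on the disc $|\omega-\ii t|\le t/2$, and the first bound in \eqref{apriori} holds with $u$ in place of $U$.

\medskip\noindent\textbf{Step 1: the error function.}
Put $\bar R_s=R_0\circ\omega_s$, so that $\partial_s\bar R=m\bar R'$. Write $G^*(z)=\overline{G(\bar z)}$. For $0.9t\le s\le t$ and $|z|\le t/5$, define
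\[
a=\frac{\bar R-\bar R^*}{m-m^*},\qquad b=\bar R-am,\qquad Q=R-aS-b=(R-\bar R)-aD .
\]
The functions $a$ and $b$ are analytic, and real on $\rr$. Their $j$th derivatives are $O(t^{1-j})$ for $|z|\le t/6$. For $R^\circ$ we have
\begin{equation}\label{Qcirc}
a^\circ=z+s(m+m^*),\qquad Q^\circ=s\bigl(K-(m+m^*)S+mm^*\bigr).
\end{equation}

We first note the crude bound
\begin{equation}\label{crude}
\|Q_s(z)\|_p\le(Cp)^C\,t\,(\eta^{-1}+\eta^{-2}),\qquad z\in\cc_+,\ |z|\le t/6 .
\end{equation}
For $R^\circ$ it follows from Lemma \ref{l:apriori}. For $R^h$ and $\eta\ge1$, apply \eqref{energy} to $R-\bar R$ along the characteristic, starting from time $0$. The drift $DR'+\frac\kappa2R''$ is at most $Ct\,\Xi\,\eta^{-2}\Im S$, and $|\sigma|^2\le t^2\eta^{-3}\Im S$. This gives \eqref{crude}. For $\eta<1$, use $|R(z)-R(z+\ii)|\le Ct\eta^{-1}\Im S(z+\ii)$.

The equations for $\bar R$ and $m$ show that both $m$ and $m^*$ are roots of $a'Y^2+(b'-\partial_sa)Y-\partial_sb$. Combine \eqref{adv} for $R$ and for $S$, and add $a'(z)$ times \eqref{zero}. We find that, along a characteristic, $Q$ has drift and noise
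\begin{equation}\label{dQ}
\mathfrak b=DQ'+\frac\kappa2(Q''+a''S+b'')+\frac{a'}sQ^\circ,\qquad \sigma_i=-\frac{u_i-a(z)-a'(z)(x_i-z)}{(x_i-z)^2}.
\end{equation}

For $q\le1/20$ let $\Omega_q=\{(s,y):0\le t-s\le qt,\ y\in\rr,\ |y|\le qt\}$. Set
\[
B_p(q)=1+\sup_{(s,y)\in\Omega_q}\Bigl\|\max_{|x_i-y|\le1}|u_i-a_s(y)|\Bigr\|_p ,
\]
where the supremum is also over the two pairs, and an empty maximum is zero. By \eqref{apriori},
\begin{equation}\label{Bcrude}
B_p(q)\le(Cp)^Ct^{3/2}.
\end{equation}
Fix $q<q'\le1/20$ and put $r=(q'-q)t/10$. Let $\sP$ denote quantities of the form $(Cp/(q'-q))^C$. We claim that
\begin{equation}\label{boot}
B_p(q)\le\sP\,B_{4p}(q')^{1/2}.
\end{equation}
If $r\le t^{1/2}$ this follows from \eqref{Bcrude}. So assume that $r>t^{1/2}$, and write $B=B_{4p}(q')$.

\medskip\noindent\textbf{Step 2: from particles to $Q$.}
Fix $(s,y)\in\Omega_q$. We show that
\begin{equation}\label{Qbound}
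\|Q_s(z)\|_p\le\sP(1+B/\eta)\qquad\text{for }|z-y|\le r,\ \eta\ge1 .
\end{equation}
Follow the characteristic through $(s,z)$ backwards for time $r$. It stays within $3r$ of $y$. Let $w$ be one of its points, and put $\delta_i=u_i-a(x_i)$ and $\chi(\zeta)=(1-(\zeta-y)^2/(6r)^2)^2$. By the residue theorem,
\[
\chi(w)Q(w)=\sum_{|x_i-y|<6r}\frac{\chi(x_i)\delta_i}{x_i-w}+\frac1{2\pi\ii}\oint_{|\zeta-y|=6r}\frac{\chi(\zeta)Q(\zeta)}{\zeta-w}\,\dd\zeta .
\]
On the circle $|\chi(\zeta)|=4(\Im\zeta/6r)^2$, so $\|\chi Q\|_{2p}\le\sP$ there by \eqref{crude}. The number of particles in any unit interval in question has $L^p$ norm at most $Cp$. Divide by $\chi(w)$, differentiate, and sum over unit intervals. This gives $\|Q^{(j)}(w)\|_{2p}\le\sP B(\Im w)^{-j}$ for $j=1,2$. Hence
\[
\|\mathfrak b\|_p\le\sP\bigl(B(\Im w)^{-2}+t^{-1}\bigr)+Ct^{-1}\|Q^\circ(w)\|_p .
\]
If $|x_i-y|<6r$ then $|\sigma_i|\le|\delta_i||x_i-w|^{-2}+C/t$. Otherwise $|\sigma_i|\le\sP(|u_i|+\langle x_i\rangle)\langle x_i\rangle^{-2}$. By \eqref{apriori},
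\[
\bigl\||\sigma|\bigr\|_p^2\le\sP\bigl(B^2(\Im w)^{-3}+t^{-1}\bigr).
\]
At the starting point of the characteristic, $\|Q\|_p\le\sP$ by \eqref{crude}. Now \eqref{energy} and Gronwall's inequality give \eqref{Qbound} for $Q^\circ$. Then \eqref{energy} gives it for the other pair.

\medskip\noindent\textbf{Step 3: from $Q$ to particles.}
Let $|x_i-y|\le1$, $10\le\ell\le r/2$, and $z=y\pm\ell+\ii\ell$. Define
\[
\mathcal TG=\frac{\Re z-x_i}\ell\,\Im G(z)-\Re\bigl[(z-x_i)G'(z)\bigr].
\]
This functional vanishes on real affine functions, and it maps $(x_j-\cdot)^{-1}$ to $2\ell^2(x_j-x_i)|x_j-z|^{-4}$. By the monotonicity of $u$,
\[
0\le\mathcal T(R-u_iS)=(a(y)-u_i)\,\mathcal TS+\mathcal T\bigl[(a-a(y))S+b+Q\bigr].
\]
Outside an event of probability $Ce^{-c\ell}$, we have $|S-\ii|+\ell|S'|\le1/10$ at both points $z$. Then $\pm\mathcal TS\ge1/2$, and the two inequalities together give
\[
|u_i-a(y)|\le C\ell+C\sum_\pm\bigl(|Q(z)|+\ell|Q'(z)|\bigr).
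\]
By H\"older's inequality, the exceptional event contributes at most $CBe^{-c\ell/2p}\le\sP B/\ell$ to the $L^p$ norm. Using \eqref{Qbound} and Cauchy's formula, we get $B_p(q)\le\sP(\ell+B/\ell)$. Take $\ell=\min(10B^{1/2},r/2)$. Since $B^{1/2}\le\sP r$ by \eqref{Bcrude}, this proves \eqref{boot}.

\medskip\noindent\textbf{Step 4: conclusion.}
Iterate \eqref{boot} with $p_j=4^jp$ and $q_j=(2-2^{-j})/40$. The product of the factors $\sP_j^{2^{-j}}$ converges, and $B_{p_j}(q_j)^{2^{-j}}\to1$ by \eqref{Bcrude}. So $B_p(1/40)\le C_p$. Then \eqref{Qbound} gives $\|Q_t(z)\|_p\le C_p$ for $|z-2\ii|\le1$.

By \eqref{Qcirc} and \eqref{mflat}, $\|K+1\|_p\le C_p\fe$ on this disc. Since $2tF_i=U_i-x_i$, we also get
\[
\Bigl\|\max_{|x_i-y|\le1}|F_i|\Bigr\|_p\le C_p(\fe+|y|/t),\qquad |y|\le t/40 .
\]
The particles with $|x_i|>t/40$ contribute $O(t^{-2})$ to the sum in \eqref{force}, by \eqref{apriori} and the Cauchy--Schwarz inequality. This proves \eqref{force}.

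Finally, $t\psi$ is a difference of two admissible functions $h$. So \eqref{hom} holds with $\alpha$ replaced by
\[
\frac{\sum_l\psi(v_l)|v_l-\omega|^{-2}}{\sum_l|v_l-\omega|^{-2}},\qquad \omega=\omega_t(0)=\ii t+O(t\fe).
\]
This ratio is $\alpha+O(\fe)$. \qed

\section{Averaged energy universality}\label{s:stein}

By inclusion--exclusion it suffices to treat sums over all $k$-tuples. We put
\[
\cO_E(x)=\sum_{i_1,\dots,i_k}O(x_{i_1}-E,\dots,x_{i_k}-E),\qquad \cG(E)=\ee\,\cO_E(x(t)).
\]

\begin{prop}\label{p:avg}
There is a number $\mathfrak s(O)$, depending only on $\beta$ and $O$, such that for all $t$-regular data
\[
\cG(\pi)=\cG(0)+O(\fe),\qquad \frac1\pi\int_0^\pi\cG(E)\,\dd E=\mathfrak s(O)+O(\fe).
\]
\end{prop}

In this section $x=x(t)$. We fix $A=A(O)$ so large that all real spectral parameters below lie in $[-A,A]$, and let $\mathcal N$ be the number of particles in this interval. It has bounded moments, so we may assume that $t$ is large in terms of $A$ and $k$.

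\subsection{Integration by parts}

Let $w_1,\dots,w_N$ be independent Gamma variables with shape $\theta$ and mean one, independent of $x$. We write $\ee_w$ for the expectation over them. Define
\[
M(y)=\sum_i\frac{w_i}{x_i-y}-\gamma,\qquad \phi(y)=2\arctan M(y)+2\pi\#\{i:x_i<y\}.
\]
The phase $\phi$ is smooth in $(y,x,w)$ and increasing in $y$. The particles are the points where $\phi\in\pi+2\pi\mathbb Z$.

For real $y$ put $r_i=w_i/(x_i-y)$, and let $\mathsf X_y$ be the vector field
\[
\dot x_i=r_i,\qquad \dot w_i=r_i^2+2w_i\sum_{j\ne i}\frac{r_j}{x_i-x_j}.
\]
Comparing poles in $\zeta$ shows that
\begin{equation}\label{XM}
\mathsf X_yM(\zeta)=\frac{(M(\zeta)-M(y))^2}{y-\zeta},\qquad \mathsf X_yM(y)=0 .
\end{equation}
We compute its divergence with respect to the joint density of $(x,w)$. Put $\Sigma=\sum_{i\ne j}r_i/(x_i-x_j)$, and evaluate $M$ at $y$. The Euclidean divergence is $M'-2\Sigma$. The factors $|\Delta|^\beta$ and $\prod w_i^{\theta-1}$ contribute $2\theta\Sigma$ and $(\theta-1)(M'-2\Sigma)$. The factor $e^{-\theta\sum w_i}$ contributes $-\theta(M+\gamma)^2$, and $f_t$ contributes $2\theta\sum_i(F_i+\gamma)r_i$. The total is
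\begin{equation}\label{divX}
\theta\,(M'-M^2+K^w),\qquad K^w(y)=\gamma^2+2\sum_i\frac{w_iF_i}{x_i-y}.
\end{equation}
We use the field $\mathsf Y_y=2(1+M(y)^2)^{-1}\mathsf X_y$, which is smooth across $x_i=y$.

We also need a cutoff. Fix an integer $n_0\ge3/\theta$. Let $L$ be the least integer $\ell\ge A+1$ such that each interval $[2j\ell,(2j+1)\ell]$, $1\le j\le k+1$, contains at least $n_0$ particles. Put $\ell_1=\lfloor t/(100(k+2))\rfloor$ and
\[
\chi(x)=\prod_{j=1}^{k+1}\chi_0\Bigl(\sum_i\varphi(x_i/\ell_1-2j)\Bigr).
\]
Here $0\le\varphi\le1$ is a bump function supported in $[0,1]$, and $\chi_0$ increases smoothly from $0$ to $1$ on $[n_0,n_0+1]$. On $\{\chi>0\}$ we have $L\le\ell_1$. By \eqref{HS}, $\|L1_{\chi>0}\|_p\le C_p$ and $\pp[\chi\ne1]\le C_pt^{-p}$.

Let $y_0,\dots,y_k$ be distinct, write $\phi_a=\phi(y_a)$, and let $g$ be a $C^1$ function of $(\phi_0,\dots,\phi_k)$. The field $\chi g\mathsf Y_{y_a}$ has divergence of mean zero. By \eqref{XM} and \eqref{divX}, this says that
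\begin{equation}\label{stein}
\ee\bigl[\chi\,(\phi'(y_a)-2)\,g\bigr]=-\frac2\theta\sum_{b\ne a}\ee\Bigl[\chi\,\frac{1-\cos(\phi_a-\phi_b)}{y_a-y_b}\,\partial_bg\Bigr]-\ee[\varepsilon(y_a)g],
\end{equation}
where
\[
\varepsilon(y)=2\chi\,\frac{K^w(y)+1}{1+M(y)^2}+\frac1\theta\,\mathsf Y_y\chi .
\]
We use \eqref{stein} only for almost every $y_a$. To justify it, insert smooth cutoffs in the variables $x_i/n$, $n^{-1}\log w_i$ and $n^{-1}\log(x_{i+1}-x_i)$, and let $n\to\infty$. The integrability needed for almost every $y$ follows from $\int\phi'=2\pi N$, $\ee|x_i-x_j|^{-1}<\infty$, and
\begin{equation}\label{rphi}
\frac{r_i^2}{1+M(y)^2}\le w_i\,\phi'(y).
\end{equation}

The function $K^w$ fluctuates by much more than $\fe$. The next lemma shows that these fluctuations are almost independent of the local phases.

\begin{lem}\label{l:err}
There is a nonnegative function $\mathcal E(y)$ of $x$ and $y$, with $\|\int_{-A}^A\mathcal E(y)\dd y\|_2\le C\fe$, such that
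\[
|\ee_w[\varepsilon(y_a)g]|\le\mathcal E(y_a)\sup_w|g|
\]
for all distinct $y_0,\dots,y_k\in[-A,A]$ and all bounded measurable $g(\phi_0,\dots,\phi_k)$.
\end{lem}

\begin{proof}
We have $\ee_w|\mathsf Y_y\chi|\le C1_{\chi\ne1}\#\{i:|x_i|\le t\}$, which is $O(t^{-1})$ in $L^2$. For the other term, fix $x$ with $\chi>0$ and assume that $|g|\le1$. Let $e(\xi)\in\rr^{k+1}$ have entries $\prod_{b\le j}(\xi-y_b)^{-1}$, $0\le j\le k$. The vector $Z=\sum_iw_ie(x_i)$ consists of the divided differences of $M+\gamma$. Given $x$, we may therefore write $g/(1+M(y_a)^2)=\Psi(Z)$ with $|\Psi|\le1$.

We claim that $H(\mu)=\ee_w\Psi(Z+\mu)$ has first and second derivatives bounded by $CL^C$. Choose $n_0$ particles in each of the $k+1$ intervals defining $L$. Let $\mathsf w\in\rr^{k+1}$ be the vector of total weights of these groups. Condition on the normalized weights within the groups and on all other weights. Then $Z=\mathsf B\mathsf w+\text{const}$, and the entries of $\mathsf w$ are independent Gamma variables of shape at least $3$. Their densities have two integrable derivatives. The entries of $\mathsf B$ are at most one. Its determinant is an average of the quantities
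\[
\det[e(\xi_0),\dots,e(\xi_k)]=\pm\frac{\Delta(\xi)}{\prod_{j,b}(\xi_j-y_b)},
\]
with one $\xi_j$ from each group. These all have the same sign, and modulus at least $cL^{-C}$. So $\|\mathsf B^{-1}\|\le CL^C$, and the claim follows.

Size-biasing $w_i$ adds to it an independent exponential variable $\mathsf e$ of mean $1/\theta$. Hence $\ee_w[w_i\Psi(Z)]=\ee H(\mathsf e\,e(x_i))$. For $|x_i|\ge A+1$ we have $e(x_i)=(1/x_i,0,\dots,0)+O(x_i^{-2})$. So there is $H_1=O(L^C)$, independent of $i$, with
\[
\frac{\ee_w[w_i\Psi(Z)]}{x_i-y_a}=\frac{H(0)}{x_i-2\ii}+\frac{H_1}{(x_i-2\ii)^2}+O\Bigl(\frac{L^C}{|x_i-2\ii|^3}\Bigr).
\]
For $|x_i|<A+1$, \eqref{rphi} shows that the same formula holds with an additional error $\ee_w\sqrt{w_i\phi'(y_a)}$. Multiply by $2F_i$ and sum. We find that $|\ee_w[(K^w(y_a)+1)\Psi(Z)]|$ is at most
\[
CL^C\Bigl(|K(2\ii)+1|+|K'(2\ii)|+\sum_i\frac{|F_i|}{|x_i-2\ii|^3}\Bigr)+2\sum_{|x_i|<A+1}|F_i|\,\ee_w\sqrt{w_i\phi'(y_a)} .
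\]
Since $\int_{-A}^A\phi'\le2\pi(\mathcal N+1)$, the lemma follows from \eqref{force}.
\end{proof}

Now let the points $y_a(r)$ move smoothly and remain distinct. Apply \eqref{stein} with $g=\partial_af$, where $f$ is $C^2$, and symmetrize in $a$ and $b$. For almost every $r$ we obtain
\begin{equation}\label{move}
\frac{\dd}{\dd r}\ee[\chi f]=\ee\,\chi\Bigl[2\sum_a\dot y_a\partial_af+\frac1\theta\sum_{a\ne b}\frac{\dot y_a-\dot y_b}{y_a-y_b}\bigl(\cos(\phi_a-\phi_b)-1\bigr)\partial_a\partial_bf\Bigr]-\sum_a\dot y_a\,\ee[\varepsilon(y_a)\partial_af].
\end{equation}
We will use this for translations and dilations.

\subsection{Proof of Proposition \ref{p:avg}}

Put $n(\phi)=\lfloor(\phi-\pi)/2\pi\rfloor$ and $f(\phi)=\prod_{a=1}^k(n(\phi_a)-n(\phi_0))$. Let $W(y)=(-1)^kW_0(y_0)\,\partial_1\cdots\partial_kO(y_1,\dots,y_k)$, where $W_0$ is a smooth compactly supported probability density. Integration by parts gives
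\[
\cO_E=\int W(y)\,f(\phi(E+y))\,\dd y ,
\]
where $\phi(E+y)=(\phi(E+y_a))_a$. We replace $n$ by a mollification, and remove the mollification at the end. All bounds are uniform in it. Write $\osc\phi=\max_{a,b}|\phi_a-\phi_b|$, which is at most $2\pi(\mathcal N+1)$. Then $|\partial_af|\le Cn'(\phi_a)(1+\osc\phi)^k$, and $n'$ has integral one over a period.

\medskip\noindent\textbf{Translations.}
For $E,s\in[0,\pi]$ consider
\[
\Theta(r)=\int W(y)\,\ee\bigl[\chi f\bigl(\phi(E+r+y)+2(s-r)\bigr)\bigr]\dd y .
\]
Here the scalar $2(s-r)$ is added to every coordinate. By \eqref{move}, $\Theta(s)-\Theta(0)=-\sum_a\int\ee[\varepsilon(y_a)g_a]\,\dd y$, where
\[
g_a=\int_0^sW(y-E-r)\,\partial_af\bigl(\phi(y)+2(s-r)\bigr)\,\dd r=O\bigl((1+\mathcal N)^k\bigr).
\]
By Lemma \ref{l:err}, $\Theta(s)=\Theta(0)+O(\fe)$. Taking $s=\pi$ shows that $\cG(E+\pi)=\cG(E)+O(\fe)$, which is the first claim. Averaging over $s$ and $E$ gives
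\begin{equation}\label{rot}
\frac1\pi\int_0^\pi\cG(E)\,\dd E=\frac1\pi\int_0^\pi\!\!\int W(y)\,\ee\bigl[\chi\bar f(\phi(E+y))\bigr]\dd y\,\dd E+O(\fe),
\end{equation}
where $\bar f(\phi)=\frac1{2\pi}\int_0^{2\pi}f(\phi+\alpha)\dd\alpha$. This function is invariant under common shifts of its arguments, and $|\bar f|+|\nabla\bar f|\le C(1+\osc\phi)^k$.

\medskip\noindent\textbf{Dilations.}
For fixed $y$, let $\Phi_a$ be the flow from time $r\in(0,1]$ to time $1$ of
\[
\dd\Phi_a=2y_a\,\dd r+\sqrt{\frac2{\theta r}}\,\bigl(\cos\Phi_a\,\dd B+\sin\Phi_a\,\dd B'\bigr),
\]
where $B$ and $B'$ are independent Brownian motions. Each $\Phi_a$ is an increasing diffeomorphism of $\rr$ which commutes with the shift by $2\pi$. The joint law of these maps is invariant under conjugation by any shift. So $u(r,\phi)=\ee\bar f(\Phi_0(\phi_0),\dots,\Phi_k(\phi_k))$ is invariant under common shifts. We claim that, uniformly in $r$,
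\begin{equation}\label{lip}
|u|+|\nabla u|\le C(1+\osc\phi)^k .
\end{equation}

Let $Z=\max_{a,b}\sup_\alpha|\Phi_a(\alpha)-\Phi_b(\alpha)|$. Then
\[
|\partial_au|\le C\,\ee\bigl[\Phi_a'(\phi_a)(1+\osc\phi+Z)^k\bigr].
\]
By shift invariance, $\ee[\Phi_a'(\alpha)Z^j]$ does not depend on $\alpha$. Averaging over a period shows that it equals $\ee Z^j$. Next, $Z\le2\pi+\max_{a,b}|\Phi_a(0)-\Phi_b(0)|$. If $y_a>y_b$, the difference $\delta$ of the two solutions started at $0$ has drift $2(y_a-y_b)\le4A$, and its noise vanishes on $2\pi\mathbb Z$. So it never crosses a multiple of $2\pi$ downwards. By Doob's inequality, after reaching such a multiple it increases by a further $8A$ with probability at most $1/2$. Hence $Z$ has uniformly exponential tails, and \eqref{lip} follows.

Apply \eqref{move} to $u(r,\cdot)$, with the points $E+ry_a$. By shift invariance $\sum_{a,b}\partial_a\partial_bu=0$. So the bracket in \eqref{move} is the generator of the flow applied to $u$, and it cancels $\partial_ru$. Thus
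\[
\ee\bigl[\chi\bar f(\phi(E+y))\bigr]=\ee\bigl[\chi u(r_0,\phi(E+r_0y))\bigr]-\sum_ay_a\int_{r_0}^1\ee[\varepsilon(E+ry_a)\partial_au]\,\dd r .
\]
After integration over $E$, the last term is $O(\fe)$ uniformly in $r_0$, by Lemma \ref{l:err} and \eqref{lip}. As $r_0\to0$ we have $\osc\phi(E+r_0y)\to0$. By \eqref{lip} and dominated convergence, the first term on the right is then $u(r_0,0)\,\ee\chi+o(1)$.

The bounded quantity $\int W(y)u(r_0,0)\dd y$ does not depend on the data. Let $\mathfrak s(O)$ be one of its limit points, as first $r_0\to0$ and then the mollification is removed. With \eqref{rot}, this proves the second claim. \qed

\section{Proof of main results}\label{s:main}

\subsection{Proof of Theorem \ref{t:main} for $\beta\ne2$}

By Lemma \ref{l:reg} we may assume that $\Lambda$ is large. Put $\tau_1=c_1\Lambda$. Condition on $x(t-\tau_1)$, and apply Lemma \ref{l:reg} and Proposition \ref{p:avg}. This gives
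\begin{equation}\label{avg2}
\cG(\pi)=\cG(0)+O(\Lambda^{-1}),\qquad \frac1\pi\int_0^\pi\cG=\mathfrak s(O)+O(\Lambda^{-1}).
\end{equation}
It remains to show that $\cG$ is nearly constant. For a function $g$ of $E\in[0,\pi]$, let $|g|_2$ be its $L^2$ norm and let $g^\circ$ be $g$ minus its mean.

Let $g(\tau,v;E)$ be the expectation of $\cO_E$ at time $\tau$ for the initial data $v$. Suppose that these data are $\tau$-regular, and take $\psi$ and $\alpha$ as in Theorem \ref{t:homog} with $t=\tau$. By \eqref{grad} and \eqref{hom},
\[
\sum_l\psi(v_l)\,\partial_{v_l}g=-\alpha\,\partial_Eg+O(\fe).
\]
By Proposition \ref{p:avg}, $g$ takes the same value at $E=0$ and $E=\pi$, up to $O(\fe)$. Wirtinger's inequality therefore gives $|(\partial_Eg)^\circ|_2\ge2|g^\circ|_2-C\fe$. By the Cauchy--Schwarz inequality,
\[
\sum_l|\partial_{v_l}g^\circ|_2^2\ge\frac{4\alpha^2}{\sum_l\psi(v_l)^2}\,\bigl(|g^\circ|_2-C\fe\bigr)_+^2 .
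\]
By \eqref{J}, the prefactor equals $2(\Im S_0-\tau\Re S_0')/(\tau(\Im S_0)^2)$, evaluated at $\ii\tau$. For regular data $|g^\circ|_2\le C$, and so
\begin{equation}\label{reverse}
\sum_l|\partial_{v_l}g^\circ|_2^2\ge\frac2\tau\Bigl[\bigl(1-C\tau|S_0'(\ii\tau)|\bigr)|g^\circ|_2^2-C\fe\,|g^\circ|_2\Bigr].
\end{equation}

Now $g(t-s,x(s);E)$ is a martingale in $s$, and its quadratic variation has density $\frac2\beta|\nabla_vg|^2$. Put
\[
\mathsf y(\tau)^2=\ee\,|g^\circ(\tau,x(t-\tau);\cdot)|_2^2 .
\]
For $t_0\le\tau\le\tau_1$, apply \eqref{reverse} to the data $x(t-\tau)$ and use Lemma \ref{l:reg}. The moments of $|g^\circ|_2$ are bounded, so the event on which these data are not regular changes $\mathsf y^2$ by at most $Ce^{-c\tau}\mathsf y$. We obtain
\[
-\frac{\dd}{\dd\tau}\mathsf y^2\ge\frac4{\beta\tau}\Bigl[\Bigl(1-\frac{C\tau}\Lambda\Bigr)\mathsf y^2-\frac{C\mathsf y}\tau\Bigr],\qquad\text{and hence}\qquad \mathsf y'\le-\frac{2\mathsf y}{\beta\tau}+\frac{C\mathsf y}\Lambda+\frac C{\tau^2}.
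\]
Since $\mathsf y(t_0)\le C$, Jensen's inequality and Gronwall's inequality give
\[
|\cG^\circ|_2\le\mathsf y(\tau_1)\le C\Lambda^{-2/\beta}\Bigl(1+\int_1^\Lambda\tau^{2/\beta-2}\dd\tau\Bigr)\le C\Lambda^{-\min(1,2/\beta)} .
\]
The last step uses $\beta\ne2$.

The same bound for the test function $\sum_a\partial_aO$ controls $|(\cG')^\circ|_2$. Together with \eqref{avg2}, it gives $\cG(0)=\mathfrak s(O)+O(\Lambda^{-\min(1,2/\beta)})$. To identify $\mathfrak s(O)$, apply this to the Gaussian $\beta$-ensemble at $E=0$. It converges in law to $\Sine$ \cite{VV}, and its counting variables have bounded moments by Lemma \ref{l:reg}. So $\mathfrak s(O)$ is the $\Sine$ expectation. \qed

\subsection{Proof of Theorem \ref{t:main} for $\beta=2$}\label{s:two}

For $\beta=2$ the preceding argument loses a logarithm, so we use the exact kernel. By Lemma \ref{l:reg}, it suffices to prove the error bound $O(\fe)$ for $t$-regular data. The process $x(t)$ is determinantal \cite{J}. Up to conjugation, its kernel is
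\[
\frac1{(2\pi\ii)^2t}\oint\dd w\int\dd z\,\frac{e^{\Phi(z)-\Phi(w)+(wx-zy)/t}}{z-w},\qquad \Phi(z)=\frac{(z+\gamma t)^2}{2t}+\sum_l\log(z-v_l).
\]
Here $w$ encircles the $v_l$, and $z$ runs along a vertical line disjoint from that contour. Since $\Phi'(z)=z/t-S_0(z)$, the points $\omega=\omega_t(0)$ and $\bar\omega$ are saddles.

Deform the $w$-contour to the two rays from $\omega$ in the directions $e^{\ii\pi/8}$ and $e^{7\ii\pi/8}$, together with their conjugates. Move the line to $\Re z=\Re\omega$. The residue at $z=w$ gives
\[
\frac1{2\pi\ii t}\int_{\bar\omega}^\omega e^{w(x-y)/t}\dd w=\frac{\sin(x-y)}{\pi(x-y)}+O(\fe),
\]
uniformly for bounded $x$ and $y$. We show that the remaining double integral is $O(1/t)$.

If $\epsilon_0$ is small, then $|S_0'|\le1/(10t)$ in the cone above the two upper rays and within $t/4$ of $\omega$. Indeed, as $\epsilon_0\to0$, the function $S_0(t\,\cdot)$ tends to $\ii$ locally uniformly in $\cc_+$, by Montel's theorem. In the part of the cone where $\Im w\ge Rt$, we have $|S_0'|\le C\Im S_0(\ii Rt)/(Rt)$, which is small for large $R$.

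Hence $\Re(\Phi(w)-\Phi(\omega))\ge c|w-\omega|^2/t$ on the upper rays. Likewise $\Re(\Phi(z)-\Phi(\omega))\le-c|z-\omega|^2/t$ on the upper half of the line. For the part of the line below $\omega-\ii t/4$, this uses
\[
\partial_\eta\Re\Phi=\eta\Bigl(\sum_l|v_l-z|^{-2}-t^{-1}\Bigr)\ge0\qquad\text{for }0\le\eta\le\Im\omega .
\]
The same bounds hold by reflection in the lower half-plane. So the contribution of $z$ and $w$ near different saddles is $O(1/t)$.

When both are near $\omega$, put $z=\omega+\sqrt t\,\zeta$ and $w=\omega+\sqrt t\,\xi$. Since $|\Phi'''|\le Ct^{-2}$ there, the contribution is $O(1/t)$ plus a bounded multiple of
\[
t^{-1/2}\iint\frac{e^{\,t\Phi''(\omega)(\zeta^2-\xi^2)/2}}{\zeta-\xi}\,\dd\zeta\,\dd\xi .
\]
Rotate the two $\xi$-rays onto the real axis. The integral then vanishes, by the symmetry $(\zeta,\xi)\mapsto(-\zeta,-\xi)$. The saddle $\bar\omega$ is treated in the same way. \qed

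\subsection{Proof of Theorem \ref{t:iff}}

If $\Lambda\to\infty$, convergence follows from Theorem \ref{t:main} by the method of moments, since the counting variables have uniformly exponential tails.

For the converse we return to the original frame, with $E=0$ and $\Im m_t(0)=1$. Put $H(z)=\Lambda(z)/\eta$ and $n(z)=\eta\Im m_t(z)$. We first show that
\begin{equation}\label{var}
\Var(\eta D_t(z))\le C\log H(z)+C/n(z)\qquad\text{if }n(z)\ge1 .
\end{equation}
The drift in \eqref{dD} is $m'D+\frac\kappa2m''+O(\Xi^2\eta^{-3})$. By \eqref{J}, the deterministic integrating factor satisfies
\[
\frac{\eta_t}{\eta_s}\Bigl|\exp\int_s^tm'\Bigr|=\exp\Bigl(-2\int_s^tJ_m\Bigr)\le1 .
\]
Hence the variance is at most $C\int_0^tJ_m+C/n$. Along the characteristic, $m_s'(z_s)=S_0'/(1-sS_0')$, with $S_0'$ evaluated at $\omega_t(z)$. So $2\int_0^tJ_m=\log H$, which proves \eqref{var}.

Suppose now that the process converges to $\Sine$ along a sequence on which $\Lambda$ is bounded. Let $\nu_N=\pi^{-1}\Im m_t(x)\dd x$. By tightness and \eqref{HS}, the measures $\nu_N$ are locally bounded. So smooth linear statistics have bounded moments, and their means and variances converge to those of $\Sine$. Pass to a subsequence along which $\nu_N\to\nu$ vaguely. By \eqref{HS},
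\[
\int\varphi(x/L)\,\dd\nu=\frac L\pi\int\varphi+O_\varphi(1).
\]
In particular $\nu([-L,L])\le CL$ for $L\ge1$. Along a further subsequence,
\[
\frac1t+\int\frac{\dd\nu_N}{1+x^2}\longrightarrow a+\int\frac{\dd\nu}{1+x^2}\qquad\text{for some }a\in[0,\infty].
\]
Since $1/d=1+tm_t'$, for each fixed $z\in\cc_+$ we have
\[
\frac1{H(z)}=\frac{|t^{-1}+\int(x-z)^{-2}\dd\nu_N|}{t^{-1}+\int|x-z|^{-2}\dd\nu_N}\longrightarrow\frac{|a+\int(x-z)^{-2}\dd\nu|}{a+\int|x-z|^{-2}\dd\nu},
\]
where the limit is $1$ if $a=\infty$. As $L\to\infty$, we have $L\int(x-Lz)^{-2}\dd\nu\to0$ and $L\int|x-Lz|^{-2}\dd\nu\to1/\eta$.

If $a=0$, then $\lim_NH(\ii L)\to\infty$ as $L\to\infty$. This contradicts \eqref{Lcomp}, which gives $H(\ii L)\le C(1+\Lambda/L)$.

If $a>0$, then $\lim_NH(Lz)\to1$ and $\liminf_Nn(Lz)\to\infty$ for each $z$. By \eqref{var}, \eqref{HS} and dominated convergence, the variance of $\sum_i\varphi(\xi_i/L)$ under $\Sine$ tends to zero as $L\to\infty$. But for nonzero $\varphi\in C_c^\infty(\rr)$, this statistic, once centered, converges to a nondegenerate Gaussian \cite{Le}. This is again a contradiction. \qed

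\subsection{Proof of Proposition \ref{p:lower}}\label{s:lower}

The $\Sine$ expectation is $\pi^{-1}\int O=0$. Let $q=\pi\rho_{\mathrm{sc}}$ and $\varphi\in C_c^\infty((-1,1))$. Substituting $y=Nq(E)(\lambda-E)$ and expanding in $1/N$ gives, uniformly in $\lambda$,
\[
\int\varphi(E)\,O\bigl(Nq(E)(\lambda-E)\bigr)\dd E=-\frac1{N^2}\Bigl(\frac\varphi{q^2}\Bigr)'(\lambda)\int yO(y)\,\dd y+O(N^{-3}).
\]
Sum over the particles and use the semicircle law. We get
\[
N\int\varphi(E)\,\ee\sum_iO(\xi_i)\,\dd E\longrightarrow\int yO(y)\,\dd y\int\frac{\varphi\,\rho_{\mathrm{sc}}'}{q^2}\,\dd E .
\]
The limit is nonzero for a suitable $\varphi$, which proves the claim. \qed

\end{document}
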